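\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\Cs}{$C^*$-algebra}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ep}{\varepsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\Rea}{\operatorname{Re}}

\newtheorem{lem}{Lemma}[section]
\newtheorem{corol}[lem]{Corollary}
\newtheorem{theor}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[lem]{Definition}
\newtheorem{rema}[lem]{Remark}

\begin{document}

\title[Real rank zero and the Corona Factorization Property]{Real rank zero, stable rank one, and the Corona Factorization Property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Corona Factorization Property is one of the weakest comparison properties that a \Cs{} can have. We show that it fails for a simple, separable, unital, nuclear \Cs{} of real rank zero and stable rank one. The algebra is quasidiagonal, satisfies the Universal Coefficient Theorem, and has a unique tracial state. It follows that for every $n$ there is a simple nuclear \Cs{} $B$ of real rank zero and stable rank one such that $M_{n+1}(B)$ is stable and $M_n(B)$ is not.

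The construction uses no characteristic classes. We adjoin invertible elements freely, controlling the order on $K_0$ by convex separation, and we then recover nuclearity by means of Kakutani's fixed point theorem.
\end{abstract}
\maketitle

\section{Introduction}

\noindent The Corona Factorization Property grew out of the absorption theorem for extensions of Elliott and Kucerovsky, \cite{EK}, and was studied systematically by Kucerovsky and Ng, \cite{KN}. It asks of a $\sigma$-unital \Cs{} $A$ that all full projections in $\mathcal{M}(A\otimes\cK)$ be properly infinite. Ortega, Perera and R\o rdam, \cite{OPR2}, identified it as a comparison property of the Cuntz semigroup. It comes last in a chain of successively weaker conditions that runs from strict comparison through $n$-comparison and $\omega$-comparison.

R\o rdam's non-stable \Cs s with stable matrix algebras, \cite{Ro1}, show that the property can fail for simple AH-algebras. These examples, like those of Villadsen, \cite{Vi}, depend on Euler classes of vector bundles over spaces of high dimension. Whether anything of the kind can happen in real rank zero was unknown for a long time. In that setting the Corona Factorization Property is a statement about projections, see \cite{OPR1}.

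The closest earlier work is the recent preprint \cite{RR0}, which gives two simple nuclear examples of real rank zero. One of them, \cite[Theorem B]{RR0}, contains both a non-zero finite projection and an infinite one. It fails the Corona Factorization Property, by Zhang's dichotomy (see \cite{OPR1}), but it is of course not stably finite. The other, \cite[Theorem A]{RR0}, is approximately subhomogeneous, has stable rank one, and has a $K_0$-group that is not weakly unperforated. Perforation, however, is compatible with the Corona Factorization Property, \cite{KN2}. These theorems therefore leave open the finite case of the problem: must a simple, stably finite \Cs{} of real rank zero have the Corona Factorization Property?

We show here that the answer is no, even if the algebra is also separable, unital, nuclear and quasidiagonal, has stable rank one and a unique trace, and satisfies the Universal Coefficient Theorem (Theorem~\ref{thm:main}). We deduce that R\o rdam's stability phenomena occur among simple nuclear \Cs s of real rank zero and stable rank one (Corollary~\ref{cor:stable}).

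The example is an inductive limit of nuclear, residually finite dimensional \Cs s, along which we keep a prescribed element of $K_0$ from becoming positive. In Section~\ref{sec:free} we show that an invertible approximant to any given element can be adjoined to a \Cs{} without creating new positivity in $K_0$. This is an analogue of results of Bergman on universal constructions of rings, \cite{Ber}. The proof combines linearization with the separation argument known in control theory as the S-procedure, cf.\ \cite{MT}.

The algebras so obtained have no reason to be nuclear. In Section~\ref{sec:ideal} we show that the obstruction to positivity can nevertheless be carried by a nuclear ideal, made of band operators with blocks of bounded rank. In Section~\ref{sec:steps} we use this ideal to build the connecting maps. As in \cite{Vi} and \cite{Ro1}, each of them is the direct sum of an inclusion and a twisted finite dimensional representation. Section~\ref{sec:limit} contains the main results.

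\section{Adjoining invertible elements}\label{sec:free}

\noindent An element of $K_0(A)$, where $A$ is unital, is \emph{positive} if it is the class of a projection in a matrix algebra over $A$. Thus $[y]-[x]$ is positive if and only if $x\oplus 1_l\precsim y\oplus 1_l$ for some $l$. We say that a unital inclusion $A\subseteq B$ \emph{reflects positivity} if every element of $K_0(A)$ with positive image in $K_0(B)$ is positive. We write RFD for residually finite dimensional. Inner products are linear in the first variable, and representations are usually suppressed from the notation.

Let $x$ and $y$ be projections over $A$, and let $r=yrx$ be a matrix over $A$. Either $r^*r$ is invertible in the corner determined by $x$, in which case $x\precsim y$, or some state of that corner vanishes on $r^*r$. Hence $x\precsim y$ if and only if there is a matrix $r=yrx$ that is injective on the range of $x$ in every representation of $A$. We call such a matrix \emph{injective}. The injective matrices form an open set.

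\begin{lem}\label{lem:sep}
Let $A$ be a unital \Cs{} and let $M$ be a matrix over $A$ with $n$ columns. Call a non-zero vector $v\in H^n$ a \emph{solution} if $H$ carries a unital representation of $A$ and $Mv=0$. Let $\lambda\mapsto Q_\lambda$ be a linear map from a finite dimensional real vector space $\Lambda$ into the self-adjoint part of $M_n(A)$. Suppose that no solution satisfies $\langle Q_\lambda v,v\rangle=0$ for all $\lambda$. Then there is a non-empty open set of $\lambda\in\Lambda$ such that $\langle Q_\lambda v,v\rangle>0$ for all solutions $v$.
\end{lem}

\begin{proof}
The vector states of the solutions of norm one are precisely the states $\omega$ of $M_n(A)$ with $\omega(M^*M)=0$. The functionals $\lambda\mapsto\omega(Q_\lambda)$ therefore form a compact convex subset of $\Lambda^*$. This set does not contain $0$, so it can be strictly separated from $0$.
\end{proof}

\noindent The next two lemmas begin in the same way. Suppose that $B$ is generated by a unital subalgebra $A$ and one further element $U$, and that $g\in K_0(A)$ is positive in $K_0(B)$. Write $g=[y]-[x]$, where $x,y$ are projections over $A$ and $x\precsim y$ over $B$. There is an injective matrix $r=yrx$ whose entries are $^*$-polynomials in $U$ with coefficients in $A$. List the terminal segments of the monomials in $r$. This gives $U_1,\dots,U_n\in\{U,U^*\}$ and matrices $r_0=yr_0$, $r_1=yr_1$, $s$ and $L$ over $A$, with $L\in M_n(A)$ strictly lower triangular, such that in every representation of $B$ we have $r\xi=r_0\xi+r_1\eta$ for $\xi=x\xi$. Here $\eta=(\eta_1,\dots,\eta_n)$ is determined recursively by $\eta_l=U_l\zeta_l$, where
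\begin{equation}\label{eq:zeta}
\zeta=s\xi+L\eta .
\end{equation}
Now consider a pair $(\xi,\eta)\neq0$, in a representation of $A$ only, such that
\begin{equation}\label{eq:sol}
x\xi=\xi,\qquad r_0\xi+r_1\eta=0,
\end{equation}
and define $\zeta$ by \eqref{eq:zeta}. Then:
\begin{itemize}
\item[($*$)] The representation does not extend, even on a larger Hilbert space, to a representation of $B$ in which $\eta_l=U_l\zeta_l$ for all $l$.
\end{itemize}
Indeed, in such an extension $r\xi=0$. Hence $\xi=0$, and then $\eta=0$.

\begin{lem}\label{lem:proj}
Let $h$ be a self-adjoint element of a unital \Cs{} $A$ and let $\ep>0$. Let $B$ be the universal \Cs{} generated by a unital copy of $A$ and a projection $p$ with
$$(1-p)(h-\ep)_+=0,\qquad p(h+\ep)_-=0 .$$
Then $A\subseteq B$, and the inclusion reflects positivity.
\end{lem}

\begin{proof}
Every representation of $A$ extends to $B$, with $p$ a spectral projection of $h$. So $A\subseteq B$. Use the notation above with $U=p$. Let the solutions be the pairs $(\xi,\eta)\ne0$ that satisfy \eqref{eq:sol} and
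\begin{equation}\label{eq:supp}
(h+\ep)_-\,\eta_l=0,\qquad (h-\ep)_+(\zeta_l-\eta_l)=0,\qquad l=1,\dots,n .
\end{equation}
Suppose that a solution on $H$ has $\langle\eta_j,\zeta_l-\eta_l\rangle=0$ for all $j,l$. The projection onto the closed span of $(h-\ep)_+H$ and $\eta_1,\dots,\eta_n$ then satisfies the relations for $p$, and it maps $\zeta_l$ to $\eta_l$. This contradicts ($*$). By Lemma~\ref{lem:sep} there is a non-empty open set of scalar matrices $\lambda\in M_n$ such that
\begin{equation}\label{eq:pos}
\Rea\,\langle\lambda\eta,\zeta-\eta\rangle>0\qquad\text{for all solutions.}
\end{equation}
A generic matrix is the product of an upper and a lower triangular matrix. We may therefore take $\lambda=S^*T$ with $S$ and $T$ invertible and lower triangular. Choose $z\in\C$ with $\Rea z<0$ such that $\kappa=zS^{-1}T$ has no eigenvalue in $(-\infty,0]$.

Let $f=\chi(h)$, where $\chi\colon\mathbb{R}\to[0,1]$ is continuous, is $0$ on $(-\infty,-\ep]$, and is $1$ on $[\ep,\infty)$. The matrix $t+(1-t)\kappa$ is invertible for $0\le t\le1$. So $W=(f+(1-f)\kappa)^{-1}$ exists in $M_n(C^*(1,h))$, and it is lower triangular. Hence $fWL$ is nilpotent, and we can put
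$$r'=\big(r_0+r_1(1-fWL)^{-1}fWs\big)x .$$
This is a matrix over $A$ with $r'=yr'x$. We claim that it is injective.

Suppose that $r'\xi=0$ and $x\xi=\xi\ne0$. Put $\eta=(1-fWL)^{-1}fWs\xi$, define $\zeta$ by \eqref{eq:zeta}, and put $\beta=W\zeta$. Then \eqref{eq:sol} holds, and
$$\eta=f\beta,\qquad \zeta-\eta=(1-f)\kappa\beta .$$
So \eqref{eq:supp} holds as well, and $(\xi,\eta)$ is a solution. But
$$\langle\lambda\eta,\zeta-\eta\rangle=\langle T\eta,S(\zeta-\eta)\rangle=\bar z\,\langle f(1-f)T\beta,T\beta\rangle$$
has non-positive real part, contrary to \eqref{eq:pos}. Thus $x\precsim y$ over $A$.
\end{proof}

\begin{lem}\label{lem:equiv}
Let $p$ and $q$ be non-zero projections in a unital \Cs{} $A$ with $[p]=[q]$ in $K_0(A)$. Let $B$ be the universal \Cs{} generated by a unital copy of $A$ and an element $U$ with $U^*U=p$ and $UU^*=q$. Then $A\subseteq B$, and the inclusion reflects positivity.
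\end{lem}

\begin{proof}
Take a representation of $A$ on $H$. After adding a large multiple of a faithful representation, $pH$ and $qH$ have the same infinite dimension. Any isometry between finite dimensional subspaces of $pH$ and $qH$ then extends to an operator satisfying the relations for $U$. In particular $A\subseteq B$.

Use the notation preceding Lemma~\ref{lem:proj}. Multiplying the rows of $s$ and $L$ by $p$ or $q$, we may assume that $\zeta_l\in U_l^*U_lH$. Let the solutions be the pairs $(\xi,\eta)\ne0$ that satisfy \eqref{eq:sol} and have $\eta_l\in U_lU_l^*H$ for all $l$. Put $(\alpha_l,\beta_l)=(\zeta_l,\eta_l)$ if $U_l=U$, and $(\alpha_l,\beta_l)=(\eta_l,\zeta_l)$ if $U_l=U^*$. Then $\alpha\in(pH)^n$ and $\beta\in(qH)^n$.

By ($*$) and the first paragraph, $\alpha$ and $\beta$ have different Gram matrices for every solution. Lemma~\ref{lem:sep} gives a self-adjoint $\lambda\in M_n$ such that $\langle\lambda\beta,\beta\rangle>\langle\lambda\alpha,\alpha\rangle$ for all solutions. Let $e_+$ be the support projection of $\lambda_+$, and put $e_-=1-e_+$. Then no solution has both $e_+\beta=0$ and $e_-\alpha=0$. In other words, the map
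$$(\xi,\eta)\mapsto(r_0\xi+r_1\eta,\;e_+\beta,\;e_-\alpha)$$
is given by an injective matrix over $A$. It follows that
$$x\oplus\bigoplus_{l=1}^nU_lU_l^*\;\precsim\;y\oplus(e_+\otimes q)\oplus(e_-\otimes p)$$
over $A$. The two sides have the classes $[x]+n[p]$ and $[y]+n[p]$, so $[y]-[x]$ is positive.
\end{proof}

\noindent We shall use two facts about an RFD \Cs{} $A$, both from \cite[Theorem 2.4]{EL}. The states with finite dimensional GNS representation are weak$^*$ dense in the state space of $A$. Also, every representation of $A$ on a Hilbert space $H$ is the pointwise strong limit of a net of representations on $H$ with finite dimensional essential subspaces.

\begin{prop}\label{prop:free}
Let $A$ be a separable, unital, RFD \Cs{}, let $a\in A$, and let $\ep>0$. Then there are a separable RFD \Cs{} $A'$, a unital inclusion $A\subseteq A'$ that reflects positivity, and an invertible element $b\in A'$ with $\|a-b\|<\ep$. If $a$ is self-adjoint, then $b$ can be taken self-adjoint.
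\end{prop}

\begin{proof}
We may assume that $a$ is not invertible. As $A$ is finite, $a$ is then neither left nor right invertible. It suffices to obtain $\|a-b\|\le5\ep$. We first ignore the requirement that the larger algebra be RFD.

If $a=a^*$, apply Lemma~\ref{lem:proj} with $h=a$. The element
$$c=(a-\ep)_+-(a+\ep)_-+\ep(2p-1)$$
is self-adjoint and invertible, and $\|a-c\|\le2\ep$.

In general, apply Lemma~\ref{lem:proj} with $h=|a|-2\ep$. Then $\|a(1-p)\|\le3\ep$ and $pa^*ap\ge\ep^2p$. So $ap$ has a range projection $q$, and $q\sim p$. As $a$ has no one-sided inverse, $1-p$ and $1-q$ are non-zero. By Lemma~\ref{lem:equiv} we can adjoin a partial isometry $U$ from $1-p$ onto $1-q$. Then $c=ap+\ep U$ is invertible and $\|a-c\|\le4\ep$.

In both cases $c$ lies in a \Cs{} $B\subseteq B(H)$ such that $A\subseteq B$ reflects positivity. Choose representations $\rho_i$ of $A$ on $H$ that converge pointwise strongly to the inclusion, with $e_i=\rho_i(1)$ of finite rank. The operators $c_i=\rho_i(a)+e_i(c-a)e_i$ converge $^*$-strongly to $c$. Write $c_i=u_i|c_i|$ with $u_i$ unitary on $e_iH$. If $c_i$ is self-adjoint, take $u_i$ to be a symmetry commuting with $c_i$. Fix $0<\delta<\min\{\ep,\|c^{-1}\|^{-1}\}$ and put
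$$b_i=c_i+u_i(\delta-|c_i|)_+=c_i+(\delta-|c_i^*|)_+u_i .$$
Then $b_i$ is invertible on $e_iH$ with $\|b_i^{-1}\|\le\delta^{-1}$, and $b_i\to c$ $^*$-strongly.

Let $A'\subseteq\prod_iB(e_iH)$ be generated by $b=(b_i)$ and the image of $A$ under $(\rho_i)$. Taking $^*$-strong limits gives a $^*$-homomorphism $A'\to B$ that restricts to the identity on $A$. Hence $A\subseteq A'$, and this inclusion reflects positivity.
\end{proof}

\section{A nuclear ideal that detects the order on $K_0$}\label{sec:ideal}

\noindent Let $\cN$ be the class of separable nuclear \Cs s that satisfy the Universal Coefficient Theorem (UCT). It contains the separable type I algebras, and it is closed under stable isomorphism, extensions, crossed products by $\Z$, and sequential inductive limits, see \cite{RS}. In particular it is closed under passing to full hereditary subalgebras.

\begin{defi}\label{def:CP}
Let $C$ be a unital \Cs{}, let $P\in M_N(C)$ be a positive contraction, and let $d\ge1$. Put
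$$h=1\oplus\big(1_d\otimes(1-P)\big)\in M_{1+dN}(C),$$
and define
$$C_{P,d}=\overline{hM_{1+dN}(C)h}+\big(0\oplus(M_d\otimes1_N)\big).$$
The second summand commutes with $h$, so $C_{P,d}$ is a unital \Cs{} in which the first summand is an ideal. We identify $C$ with the upper left corner of $C_{P,d}$. We write $C_P=C_{P,1}$, and we let $k$ denote the projection $0\oplus1_N$ in $C_P$.
\end{defi}

\noindent Let $Y$ be a compact metrizable space. Let $\mathcal{L}(Y)$ be the \Cs{} of bounded, $^*$-strongly continuous functions $Y\to B(\ell^2)$, that is, of adjointable operators on the Hilbert module $C(Y,\ell^2)$. Let $q_1,q_2,\dots$ be pairwise orthogonal finite rank projections on $\ell^2$ with sum $1$. An element $X\in\mathcal{L}(Y)$ is a \emph{band operator} if there is $n$ such that $q_iXq_j=0$ whenever $|i-j|>n$. We call a band operator \emph{thin} if the ranks of the blocks $q_iX(t)q_j$ are bounded independently of $i$, $j$ and $t\in Y$. The thin operators form a $^*$-ideal in the $^*$-algebra of band operators. For $z\in\T$ put $u_z=\sum_jz^jq_j$.

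\begin{lem}\label{lem:thin}
Let $C_1\subseteq\mathcal{L}(Y)$ be a separable \Cs{} of norm limits of band operators, and suppose that $u_z\in C_1$ for every root of unity $z$. If $I$ is an ideal in $C_1$ consisting of norm limits of thin operators, then $I\in\cN$.
\end{lem}

\begin{proof}
The action $\gamma_z=\operatorname{Ad}u_z$ of $\T$ is point-norm continuous on the closure of the band operators. It leaves $I$ invariant, because the roots of unity are dense in $\T$. Averaging over $\T$ takes thin operators to block diagonal thin operators. So the fixed point algebra $I^\gamma$ lies in the closure $\mathcal{D}$ of the set of block diagonal thin operators.

Let $X$ be block diagonal and thin. Evaluation at the blocks gives a separating family of representations of $\overline{X^*\mathcal{D}X}$ of bounded dimension. This hereditary subalgebra is therefore subhomogeneous, and so the ideal of $\mathcal{D}$ generated by $X$ is of type I. These ideals have dense union. Hence $\mathcal{D}$ is of type I, and so is its subalgebra $I^\gamma$.

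The minimal projections of $C^*(\T)$ sum strictly to $1$ in the multiplier algebra of $I\rtimes_\gamma\T$, and each of them cuts out a corner isomorphic to $I^\gamma$. Thus $I\rtimes_\gamma\T$ is of type I. By Takai duality, $I\otimes\cK\cong(I\rtimes_\gamma\T)\rtimes\Z$ belongs to $\cN$.
\end{proof}

\noindent The proposition below is the heart of the construction. Note that $A$ is not assumed to be nuclear, or even exact. We shall use Kakutani's theorem in the following form, \cite{Gl}: a correspondence from a non-empty compact convex subset of a locally convex space to itself has a fixed point, provided that it has closed graph and non-empty convex values.

\begin{prop}\label{prop:key}
Let $A$ be a separable, unital, RFD \Cs{} and let $m,N\ge1$. Then there are a separable RFD \Cs{} $C$ containing $A$ unitally, an ideal $J\in\cN$ of $C$ with $A\cap J=0$, and a positive contraction $P=(P_{\alpha\beta})\in M_N(J)$, such that:
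\begin{enumerate}
\item[(i)] $\sum_{\alpha=1}^NP_{\alpha\alpha}\le m\cdot1$.
\item[(ii)] If $g\in K_0(A)$ is not positive, then $g+m[k]$ is not positive in $K_0(C_P)$.
\end{enumerate}
\end{prop}

\begin{proof}
The condition $A\cap J=0$ can be arranged at the end. Replace $C$, $J$ and $P$ by $A\oplus C$, $0\oplus J$ and $0\oplus P$, and embed $A$ diagonally. We therefore ignore this condition.

\emph{Construction.} Let $\Omega$ be the compact convex set of positive functionals of norm at most one on $A\otimes\cK$. Each $\omega\in\Omega$ determines a unital representation of $A$ on a Hilbert space $H_\omega$, generated by vectors $\xi_1(\omega),\xi_2(\omega),\dots$ with
$$\omega(a\otimes e_{ij})=\langle a\xi_j(\omega),\xi_i(\omega)\rangle .$$
The set of $\omega$ with $\dim H_\omega<\infty$ is dense in $\Omega$, because each $M_n(A)$ is RFD. The sections $a\xi_i$ generate a countably generated Hilbert $C(\Omega)$-module with fibres $H_\omega$, on which $A$ acts faithfully. By Kasparov's stabilization theorem this module is a direct summand of $C(\Omega,\ell^2)$. We may thus regard $A$ as a subalgebra of $\mathcal{L}(\Omega)$ whose unit is a projection $e$ with $e(\omega)\ell^2=H_\omega$.

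Let $a_1,a_2,\dots$ be dense in the self-adjoint part of $A$. If $Q$ is a finite rank projection on $\ell^2$, then $a_iQ\in C(\Omega,\cK)$. We can therefore choose finite rank projections $0=Q_0\le Q_1\le\cdots$, increasing to $1$, such that
$$\|(1-Q_{j+1})a_iQ_j\|<2^{-j},\qquad i\le j .$$
Put $q_j=Q_j-Q_{j-1}$. Each $a_i$ differs from its block tridiagonal part by the norm convergent sum $\sum_j(1-Q_{j+1})a_iq_j\in C(\Omega,\cK)$ and the adjoint of this sum. So $A$ consists of limits of band operators.

Let $\Pi_j$ be the set of positive contractions on $\C^N\otimes q_j\ell^2$ of trace at most $m$. Put $\Pi=\prod_j\Pi_j$ and $Y=\Omega\times\Pi$, and regard $\mathcal{L}(\Omega)$ as a subalgebra of $\mathcal{L}(Y)$. Define $\widetilde P\in M_N(\mathcal{L}(Y))$ by
$$\widetilde P(t)=\bigoplus_j\pi_j,\qquad t=(\omega,\pi_1,\pi_2,\dots).$$
For $\delta>0$ the operator $(\pi_j-\delta)_+$ has rank at most $m/\delta$. Hence the entries of $\widetilde P$ are limits of thin operators.

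Let $C_1$ be generated by $A$, the entries of $\widetilde P$, and the unitaries $u_z$ with $z$ a root of unity. Let $J_1$ be the ideal of $C_1$ generated by the entries of $\widetilde P$. Put
$$C=eC_1e,\qquad J=eJ_1e,\qquad P=(1_N\otimes e)\widetilde P(1_N\otimes e).$$
The algebra $J$ is a full hereditary subalgebra of an ideal of $C_1$ contained in $J_1$. So $J\in\cN$ by Lemma~\ref{lem:thin}. Evaluation at $t=(\omega,\pi)$ represents $C$ on $H_\omega$. Since $t\mapsto\|X(t)\|$ is lower semicontinuous for $X\in C$, the finite dimensional representations among these are separating, and $C$ is RFD. The operator $\sum_\alpha\widetilde P_{\alpha\alpha}$ is positive and block diagonal, with blocks of trace at most $m$. This gives (i).

The trace bound was chosen to ensure the following.
\begin{itemize}
\item[($\dagger$)] For any $\kappa_1,\dots,\kappa_m\in\C^N\otimes\ell^2$ there is $\pi\in\Pi$ such that $\bigoplus_j\pi_j$ fixes $\kappa_1,\dots,\kappa_m$.
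\end{itemize}
Indeed, let $\pi_j$ be the projection onto the span of the $j$th components of these vectors. It follows from ($\dagger$) that $1-P$ is not invertible. So $C_P$ has a character that is $1$ on $k$ and vanishes on the ideal in Definition~\ref{def:CP}.

\emph{Proof of} (ii). Suppose that $g$ is not positive but that $g+m[k]$ is. The unit of $C_P$ is $e+k$. So we can write $g=[y]-[x]$, with $x,y$ projections in some $M_n(A)$, in such a way that for some $l$ there is an isometry
$$r\colon x\oplus k^{\oplus l}\longrightarrow y\oplus k^{\oplus l}\oplus k^{\oplus m}$$
over $C_P$. The character takes $r$ to an isometry $\C^l\to\C^{l+m}$. After multiplying $r$ by a scalar unitary we may assume that this is the inclusion of the first $l$ coordinates.

Put $R=(1-P)^{1/2}$, and use the same letter for direct sums of copies of $R$. Let $r_0$ be the component of $r$ that maps into $y$. Apart from the scalar part, the other two components of $r$ are limits of matrices of the form $RX$, with $X$ a matrix over $C$. Hence there are matrices $r_1,r_2$ over $C$ such that the map
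$$\tilde r\colon v=(v',v'')\mapsto\big(r_0v,\;v''+Rr_1v,\;Rr_2v\big)$$
is within $1/2$ of $r$. Thus, at every point $(\omega,\pi)$ of $Y$,
\begin{equation}\label{eq:below}
\|\tilde rv\|\ge\tfrac12\|v\|,\qquad v\in xH_\omega^n\oplus H_\omega^{lN}.
\end{equation}

Put $n'=n+lN$, $\tilde x=x\oplus1_{lN}$ and $\tilde y=y\oplus1_{lN}$. As $g$ is not positive, $\tilde x\not\precsim\tilde y$ in $M_{n'}(A)$. Let $\Omega_0$ be the non-empty compact convex set of $\omega\in\Omega$ with $\omega(\tilde x)=1$, and put $Y_0=\Omega_0\times\Pi$. For $\omega\in\Omega_0$ the vector
$$\xi=(\xi_1,\dots,\xi_{n'})=(\xi',\xi'')\in xH_\omega^n\oplus H_\omega^{lN}$$
has norm one, and its components generate $H_\omega$. Define continuous vector valued functions on $Y_0$ by
$$v=(\xi',R\xi''),\qquad w=(r_0v,\;\xi''+r_1v),\qquad(\kappa_1,\dots,\kappa_m)=r_2v .$$
At the point $t=(\omega,\pi)$ we have $\kappa_i(t)\in H_\omega^N$, and $w(t)$ lies in $\tilde yH_\omega^{n'}$, which is the closure of $\tilde yM_{n'}(A)\tilde x\,\xi(\omega)$.

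Let $\delta>0$. A partition of unity gives a norm continuous map $b\colon Y_0\to\tilde yM_{n'}(A)\tilde x$ with
$$\|w(t)-b(t)\xi(\omega)\|<\delta,\qquad t=(\omega,\pi)\in Y_0 .$$
For $t\in Y_0$, let $\Phi(t)$ be the set of points $t'=(\omega',\pi')\in Y_0$ such that
$$\omega'\big(b(t)^*b(t)\big)=0,\qquad\widetilde P(t')\kappa_i(t)=\kappa_i(t),\quad i=1,\dots,m .$$
The first condition can be met, because $\tilde x\not\precsim\tilde y$ and so $b(t)$ is not injective. The second can be met by ($\dagger$). Hence $\Phi(t)$ is non-empty. It is convex, and $\Phi$ has closed graph. By Kakutani's theorem there is $t$ with $t\in\Phi(t)$.

At this point $b(t)\xi=0$, so $\|w\|<\delta$. Also $P\kappa_i=\kappa_i$, so $Rr_2v=0$. Therefore
$$\|\tilde rv\|=\big\|\big(r_0v,\;R(\xi''+r_1v),\;0\big)\big\|\le\|w\|<\delta,$$
and $\|v\|<2\delta$ by \eqref{eq:below}. It follows that $\|\xi'\|<2\delta$ and $\|\xi''\|<\delta+2\delta\|r_1\|$. As $r_1$ was chosen before $\delta$, this contradicts $\|\xi\|=1$ when $\delta$ is small.
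\end{proof}

\begin{rema}\label{rem:phi}
Keep the notation of Proposition~\ref{prop:key}. Let $A_0\subseteq A$ be a unital subalgebra and let $\sigma\colon A_0\to M_d$ be a unital representation. Then
$$\varphi_\sigma(a)=a\oplus(\sigma(a)\otimes1_N)$$
defines a unital embedding of $A_0$ into $C_{P,d}$. The algebra $C_{P,d}$ is the corner of $M_d(C_P)$ given by $1\oplus k\oplus\dots\oplus k$, and the image of $(\varphi_\sigma)_*(g)$ in $K_0(C_P)$ is $g+\sigma_*(g)[k]$. Consequently, if $g\in K_0(A_0)$ is not positive in $K_0(A)$ and $\sigma_*(g)\le m$, then $(\varphi_\sigma)_*(g)$ is not positive in $K_0(B)$ for any \Cs{} $B$ with $\varphi_\sigma(A_0)\subseteq B\subseteq C_{P,d}$.
\end{rema}

\section{The connecting maps}\label{sec:steps}

\noindent Let $\cC$ be the class of unital RFD \Cs s in $\cN$. We establish three embedding results for this class. The first is a nuclear version of Proposition~\ref{prop:free}. To prove it we join the invertible element given by that proposition to one that lies in a nuclear algebra. We then evaluate the path at a quasicentral approximate unit for the ideal $J$, as in the construction of Connes and Higson, \cite{CH}.

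\begin{prop}\label{prop:inv}
Let $A\in\cC$, let $g\in K_0(A)$ be an element that is not positive, let $a\in A$, and let $\ep>0$. Then there are $B\in\cC$ and a unital embedding $\varphi\colon A\to B$ such that $\varphi_*(g)$ is not positive and $\varphi(a)$ is within $\ep$ of an invertible element of $B$. If $a$ is self-adjoint, then this element can be taken self-adjoint.
\end{prop}

\begin{proof}
We may assume that $a$ is not invertible, and it suffices to obtain the estimate with $3\ep$. Take $A'$ and $b$ as in Proposition~\ref{prop:free}, and let $u=b|b|^{-1}$.

For $\delta>0$ we define a path $G(t)$, $0\le t\le1$, of invertible elements in $M_3(A')$ with
$$G(0)=\begin{pmatrix}a&\delta\\ \delta&0\end{pmatrix}\oplus\delta^2u,\qquad
G(1)=b\oplus\delta^2\begin{pmatrix}0&1\\1&0\end{pmatrix}.$$
First move $a$ to $b$ along a straight line, and move $u$ to $b$ along $u|b|^s$. Then follow the two paths
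$$\begin{pmatrix}b&s\delta\\ s\delta&(s^2-1)\delta^2b^{-1}\end{pmatrix}\oplus\delta^2b,
\qquad
b\oplus\delta^2\begin{pmatrix}-b^{-1}\cos\theta&\sin\theta\\ \sin\theta&b\cos\theta\end{pmatrix},$$
with $s$ going from $1$ to $0$, and $\theta$ from $0$ to $\pi/2$. On the first of these the Schur complement of $b$ is $-\delta^2b^{-1}$. On the second the $2\times2$ matrix has commuting entries and determinant $-1$. So each $G(t)$ is invertible. It is self-adjoint if $a$ and $b$ are. Fix $\delta$ so small that $\|G(t)-\diag(a,0,0)\|<2\ep$ for all $t$.

As $A$ is RFD and $a$ is not invertible, there is a unital representation $\sigma\colon A\to M_d$ such that $\sigma(a)$ has a singular value less than $\ep$. Choose $a_0\in M_d$ with one dimensional kernel and $\|\sigma(a)-a_0\|<\ep$. Choose unit vectors $\zeta\in\ker a_0$ and $\zeta'\in\ker a_0^*$. If $a=a^*$, take $a_0=a_0^*$ and $\zeta=\zeta'$. Consider the isometries $V=1\oplus\zeta\oplus\zeta$ and $V'=1\oplus\zeta'\oplus\zeta'$ from $\C^3$ into $\C\oplus\C^d\oplus\C^d$, and put
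$$F(t)=V'G(t)V^*+(0\oplus a_0\oplus a_0)\in M_{1+2d}(A').$$
Let $\varphi(c)=c\oplus\sigma(c)\oplus\sigma(c)$ for $c\in A$. Then $F(t)$ is invertible, it is self-adjoint if $a$ is, and $\|F(t)-\varphi(a)\|<3\ep$. Moreover,
$$F(0)\in D_0:=M_{1+d}(A)\oplus M_d(C^*(u)),\qquad F(1)\in A'\oplus M_{2d}.$$
Note that $D_0\in\cN$, because $u$ is unitary.

Apply Proposition~\ref{prop:key} to $A'$, with $N=1$ and $m\ge2\sigma_*(g)$, to obtain $C$, $J$ and $P$. Put
$$D=D_0+M_{1+2d}(J),\qquad B=D\cap C_{P,2d}.$$
The algebra $D$ is an extension of $D_0$ by $M_{1+2d}(J)$, so $D\in\cN$. The element $h=1\oplus(1_{2d}\otimes(1-P))$ belongs to $D$. It is full in $D$, since it is congruent to $1$ modulo $M_{1+2d}(J)$ and dominates $1\oplus0$. Hence
$$\overline{hDh}=D\cap\overline{hM_{1+2d}(C)h}$$
belongs to $\cN$. This is an ideal of finite codimension in $B$, so $B\in\cN$. Being a unital subalgebra of $M_{1+2d}(C)$, the algebra $B$ is RFD, and so $B\in\cC$. We have $\varphi(A)\subseteq B$. As $g$ is not positive in $K_0(A')$, Remark~\ref{rem:phi} shows that $\varphi_*(g)$ is not positive in $K_0(B)$.

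It remains to find the invertible element. Let $(e_i)$ be an approximate unit of positive contractions for $J$ that is quasicentral in $C$, and put
$$f_i=1-(1-P)^{1/2}(1-e_i)(1-P)^{1/2}.$$
Then $f_i\in J$, $P\le f_i\le1$, and $\|f_i-e_i\|\to0$. Write $E_\infty=\ell^\infty(E)/c_0(E)$ for a \Cs{} $E$. There is a unital $^*$-homomorphism
$$\Psi\colon C([0,1])\otimes M_{1+2d}(A')\to M_{1+2d}(C)_\infty,\qquad\chi\otimes X\mapsto(\chi(f_i)X)_i .$$
We claim that $\Psi(F)\in B_\infty$.

Take a partition $0=t_0<\dots<t_l=1$. Let $\chi_0^2,\dots,\chi_l^2$, with $\chi_j\ge0$, be the piecewise linear partition of unity with $\chi_j(t_j)=1$. The functions $\sum_j\chi_j^2\otimes F(t_j)$ approximate $F$ uniformly as the partition gets finer. It therefore suffices to show that
$$X_{ij}=\chi_j(f_i)F(t_j)\chi_j(f_i)$$
belongs to $B$ for all $i$ and $j$.

If $j>0$, then $\chi_j(f_i)\in J$. If $j=0$, then $\chi_j(f_i)\in1+J$ and $F(t_j)\in D_0$. In both cases $X_{ij}\in D$. Next, since $1-f_i\le1-P$, the element $\chi(f_i)$ lies in $\overline{(1-P)C(1-P)}$ whenever $\chi(1)=0$. This gives $X_{ij}\in C_{P,2d}$ for $j<l$. Finally, $F(1)=b\oplus c$ with $c\in M_{2d}$, so that
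$$X_{il}=\chi_l(f_i)\,b\,\chi_l(f_i)\oplus\big(c\otimes1-c\otimes(1-\chi_l^2)(f_i)\big)$$
also lies in $C_{P,2d}$. The claim follows.

Thus $\Psi(F)$ is an invertible element of $B_\infty$, self-adjoint if $a$ is, at distance less than $3\ep$ from $\varphi(a)$. Represent it by a sequence in $B$, of self-adjoint elements in the self-adjoint case. Any sufficiently late term of this sequence has the required properties.
\end{proof}

\noindent For the other two results we apply Proposition~\ref{prop:key} to $A\in\cC$ itself, with $N>m$, and put $D=A+J$. Then $D\in\cC$ and $P\in M_N(D)$. The ideal of $D_{P,d}$ described in Definition~\ref{def:CP} is a full hereditary subalgebra of $M_{1+dN}(D)$, so $D_{P,d}\in\cC$ as well.

Let $e=1\oplus0\in D_{P,d}$. For $\alpha=1,\dots,N$, let $w_\alpha\in(1-e)D_{P,d}\,e$ be the $\alpha$th column of $(1-P)^{1/2}$, placed in the first of the $d$ lower blocks. By Proposition~\ref{prop:key}~(i),
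\begin{equation}\label{eq:w}
\sum_{\alpha=1}^Nw_\alpha^*w_\alpha=\sum_{\alpha=1}^N(e-P_{\alpha\alpha})\ge(N-m)e,\qquad\sum_{\alpha=1}^Nw_\alpha w_\alpha^*\le1-e .
\end{equation}

\begin{prop}\label{prop:full}
Let $A\in\cC$, let $g\in K_0(A)$ be an element that is not positive, let $a\in A$ be non-zero, and let $\ep>0$. Then there are $B\in\cC$ and a unital embedding $\varphi\colon A\to B$ such that $\varphi_*(g)$ is not positive, $\varphi(a)$ is full, and $\|\tau\circ\varphi-\tau'\circ\varphi\|<\ep$ for all tracial states $\tau,\tau'$ on $B$.
\end{prop}

\begin{proof}
Choose a unital representation $\sigma\colon A\to M_d$ with $\sigma(a)\ne0$. Take positive integers $m\ge\sigma_*(g)$ and $N>m+4/\ep$. Put $B=D_{P,d}$ and $\varphi=\varphi_\sigma$. By Remark~\ref{rem:phi}, $\varphi_*(g)$ is not positive.

The ideal generated by $\varphi(a)$ contains $(1-e)\varphi(a)$, which is a non-zero element of $0\oplus(M_d\otimes1_N)$. So it contains $1-e$, hence each $w_\alpha$, and hence $e$ by \eqref{eq:w}. Thus $\varphi(a)$ is full.

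If $\tau$ is a tracial state on $B$, then $\tau(e)\le1/(N-m)<\ep/4$ by \eqref{eq:w}. With $\mathrm{tr}$ the tracial state on $M_d$, we have
$$\tau(\varphi(c))=\tau(c\oplus0)+(1-\tau(e))\,\mathrm{tr}(\sigma(c)),\qquad c\in A .$$
Hence $\|\tau\circ\varphi-\mathrm{tr}\circ\sigma\|\le2\tau(e)<\ep/2$.
\end{proof}

\begin{prop}\label{prop:z}
Let $A\in\cC$, let $g\in K_0(A)$ be an element that is not positive, and let $n\ge1$. Then there are $B\in\cC$, a unital embedding $\varphi\colon A\to B$, and a projection $z$ in a matrix algebra over $B$, such that $1_B\precsim z^{\oplus(n+1)}$ and $\varphi_*(g)+n[z]$ is not positive.
\end{prop}

\begin{proof}
Take $m=n$, $N=n+1$ and $d=1$. Then $g+n[k]$ is not positive in $K_0(D_P)$. By \eqref{eq:w} the column $(w_\alpha)$ is injective, so $e\precsim k^{\oplus(n+1)}$.

Apply Proposition~\ref{prop:full} to the algebra $D_P$, the class $g+n[k]$, and the element $e$. We obtain $\psi\colon D_P\to B_1$ with $\psi(e)$ full. Put $B=\psi(e)B_1\psi(e)\in\cC$, and let $\varphi$ be the restriction of $\psi$ to $A$. Since $B$ is a full corner of $B_1$, the projection $\psi(k)$ is equivalent to a projection $z$ over $B$. This $z$ has the stated properties.
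\end{proof}

\section{The Corona Factorization Property and stability}\label{sec:limit}

\noindent We need the following consequence of \cite[Theorem 5.11]{OPR2}. Suppose that a unital \Cs{} $A$ has the Corona Factorization Property, and that $z_1,z_2,\dots$ are projections over $A$ with $1_A\precsim z_j\oplus z_j$ for all $j$. Then $1_A\precsim z_1\oplus\dots\oplus z_l$ for some $l$.

\begin{theor}\label{thm:main}
There is a simple, separable, unital, nuclear \Cs{} $A$ of real rank zero and stable rank one that does not have the Corona Factorization Property. It is quasidiagonal, satisfies the UCT, and has a unique tracial state.

More precisely, let $(n_j)$ be a sequence of positive integers in which every positive integer occurs infinitely often. Then $A$ can be chosen so that there are projections $z_1,z_2,\dots$ over $A$ with
\begin{equation}\label{eq:main}
1_A\precsim z_j^{\oplus(n_j+1)},\qquad 1_A\not\precsim z_1^{\oplus n_1}\oplus\dots\oplus z_j^{\oplus n_j},\qquad j\ge1 .
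\end{equation}
\end{theor}

\begin{proof}
We construct algebras $\C=A_1\subseteq A_2\subseteq\cdots$ in $\cC$ with a common unit, and projections $z_j$ over $A_{j+1}$, such that
$$g_j=n_1[z_1]+\dots+n_{j-1}[z_{j-1}]-[1]$$
is not positive in $K_0(A_j)$. This holds for $g_1=-[1]$.

As soon as $A_i$ has been constructed, fix a countable set $S_i$ of non-zero elements of $A_i$ with three properties: it is dense in $A_i$; its self-adjoint elements are dense in the self-adjoint part of $A_i$; and it meets every non-zero ideal of $A_i$. For the last property it suffices to include $(c-1/2)_+$ for all $c$ in a dense set of positive elements of norm one. By the usual diagonal enumeration we choose, at stage $j$, an element $a_j\in S_1\cup\dots\cup S_j$, in such a way that every element of $\bigcup_iS_i$ is chosen infinitely often.

To pass from $A_j$ to $A_{j+1}$, apply Propositions~\ref{prop:inv}, \ref{prop:full} and \ref{prop:z} in turn, to the images of $g_j$ and $a_j$, with $\ep=1/j$ and $n=n_j$. Then $g_{j+1}$ is not positive, $1\precsim z_j^{\oplus(n_j+1)}$, and:
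\begin{itemize}
\item[(a)] $a_j$ is within $1/j$ of an invertible element of $A_{j+1}$, which is self-adjoint if $a_j$ is;
\item[(b)] $a_j$ is full in $A_{j+1}$;
\item[(c)] the restrictions to $A_j$ of any two tracial states on $A_{j+1}$ differ by less than $1/j$ in norm.
\end{itemize}

Let $A$ be the inductive limit. Then $A\in\cN$. As the closure of an increasing union of unital RFD subalgebras, $A$ is quasidiagonal and has a tracial state. This state is unique by (c). By (a), $A$ has stable rank one and real rank zero. A non-zero ideal of $A$ has non-zero intersection with some $A_i$, so it meets $S_i$, and by (b) it is all of $A$. Thus $A$ is simple.

The second relation in \eqref{eq:main} holds in $A_i$ for every $i>j$, because $g_i$ is not positive. It therefore holds in $A$. Finally, the projections $z_j$ with $n_j=1$ satisfy $1_A\precsim z_j\oplus z_j$, while no finite direct sum of distinct ones among them dominates $1_A$. So $A$ does not have the Corona Factorization Property.
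\end{proof}

\noindent By \cite[Proposition 2.17 and Theorem 5.11]{OPR2}, the Cuntz semigroup of $A$ fails $\omega$-comparison, and hence $n$-comparison for every $n$. We turn to the consequences for stability.

\begin{corol}\label{cor:stable}
There are simple, separable, nuclear \Cs s $B_1,B_2,\dots$ and $B_\infty$, all of real rank zero and stable rank one and all stably isomorphic to each other, such that:
\begin{enumerate}
\item[(i)] For finite $n$, the algebra $M_d(B_n)$ is stable if and only if $d>n$.
\item[(ii)] The algebra $B_\infty$ has no non-zero bounded trace, and $M_d(B_\infty)$ is not stable for any $d$.
\end{enumerate}
\end{corol}

\begin{proof}
Let $A$ be as in Theorem~\ref{thm:main}, and realize the projections $z_j$ as pairwise orthogonal projections in $A\otimes\cK$. For an infinite set $I$ of indices, let $B_I$ be the hereditary subalgebra generated by $\{z_j:j\in I\}$. It is stably isomorphic to $A$, so it is simple and nuclear and has real rank zero and stable rank one.

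By \cite{HR}, a \Cs{} with a countable approximate unit of projections is stable if and only if each of its projections is equivalent to a projection orthogonal to it. Since $A$ is simple and unital, it follows that $M_d(B_I)$ is stable if and only if for every $l$ there is $l'>l$ such that
\begin{equation}\label{eq:tail}
1_A\precsim\bigoplus_{j\in I,\ l<j\le l'}z_j^{\oplus d}.
\end{equation}

For (i), put $B_n=B_I$ with $I=\{j:n_j=n\}$. By \eqref{eq:main}, condition \eqref{eq:tail} can be met if $d>n$ and cannot be met if $d\le n$.

For (ii), let $I$ contain exactly $n+1$ indices $j$ with $n_j=n$, for each $n$, and put $B_\infty=B_I$. Given $d$, we have $n_j\ge d$ for all but finitely many $j\in I$. So \eqref{eq:tail} fails for large $l$. The trace $\tau$ on $A$ satisfies $\tau(z_j)\ge1/(n_j+1)$, whence $\sum_{j\in I}\tau(z_j)=\infty$. Every bounded trace on $B_\infty$ is the restriction of a multiple of $\tau$, and must therefore be zero.
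\end{proof}

\begin{rema}
The algebras $A_j$ in the proof of Theorem~\ref{thm:main} are nuclear and RFD, but the construction does not make them subhomogeneous. We do not know whether the algebra in that theorem can be taken to be approximately subhomogeneous.
\end{rema}

\end{document}
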